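\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}

\title{Hilbert irreducibility for arbitrary dense sets of rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an algebraic extension of a complex function field with infinitely many subextensions of one degree contains the function field of a positive-dimensional variety of general type (Theorem 1.1). We combine this with the Bombieri--Lang statement on rational points, a proof of which has just appeared in preprint form. The result is a form of Hilbert's Irreducibility Theorem for every variety over a finitely generated field of characteristic zero and every Zariski-dense set of rational points on it: in each degree, only finitely many covers are exceptional (Theorem 1.3).

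As a first application, the irreducibility theorems over algebraic groups extend to non-linear groups of automorphisms and to products of two dense sets. A second application describes the points of an orbit of a rational map which lift to a given cover. A third extends Pisot's $d$-th root theorem and the theorem of Ferretti and Zannier to holonomic sequences.
\end{abstract}

\section{Introduction}

A Zariski-dense set of rational points of a variety may well lift to a cover: it may have been obtained from that cover in the first place. Hilbert's Irreducibility Theorem and its later extensions assert that certain particular sets do not lift. Here we ask how much of the theorem survives when nothing is assumed about the variety or about the set.

Let $\kappa$ be a field finitely generated over $\Q$. Varieties are integral and quasi-projective. A \emph{cover} of a variety $X$ is a dominant, generically finite morphism of varieties $\pi:Y\to X$. Two covers are \emph{equivalent} if their function fields are isomorphic over that of $X$. A cover is \emph{ramified over} a prime divisor of a normal variety $X$ if the corresponding valuation ramifies in the function field of $Y$.

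Corvaja [C, Theorem 1.6], building on work of Ferretti and Zannier [F-Z], proved that a Zariski-dense semigroup of rational points of a connected linear algebraic group cannot be lifted to finitely many ramified covers. Zannier [Z2] obtained analogous results for other commutative groups, and abelian varieties were treated in [C-D-J-L-Z]. The group law is essential to these proofs. Corvaja also observed that the statement fails for general dense sets: the matrices in $\SL_2(\mathbb Z)$ with square trace are dense and lift to a ramified double cover. Later, Corvaja and Zannier [C-Z] asked whether the conclusion, which they named the weak Hilbert property, holds for the set of all rational points of a smooth projective variety whenever that set is dense.

We shall show that the failure of Hilbert's theorem is always confined to finitely many covers of each degree. The reason is the following geometric fact, which is our main theorem.

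\begin{theorem}
Let $F$ be a finitely generated extension of $\C$ and let $L$ be an algebraic extension of $F$. Suppose that, for some integer $d$, there are infinitely many fields $E$ with $F\subset E\subset L$ and $[E:F]=d$. Then $L$ contains the function field of a complex variety of general type of positive dimension.
\end{theorem}

\begin{corollary}
Let $Y_1,Y_2,\dots$ be pairwise inequivalent covers of bounded degree of a complex variety $X$. If $k$ is large enough, every component of $Y_1\times_X\cdots\times_XY_k$ which dominates $X$ has a dominant rational map to a variety of general type of positive dimension.
\end{corollary}

The fields $\C(x^{1/\ell})$ show that the degrees must be bounded. The covers $z^2=x-i$, $i=1,2,\dots$, of the $(x,y)$-plane show that the fibre products need not themselves be of general type.

For curves, Theorem 1.1 follows from the Riemann--Hurwitz formula. In higher dimension the closest result we know is the fibred power theorem of Caporaso, Harris and Mazur [C-H-M] and Abramovich [A], which concerns one algebraic family of varieties of general type. Sengupta [S] has a finiteness theorem of a related kind for the adjoint-rigid covers which occur in Manin's conjecture. Our covers belong to no bounded family, and none of them need have any positivity. For instance, the Cremona transforms of a rational double plane are all rational, although their branch curves have unbounded degree. Such branch curves have very bad singularities, which they may share with one another, so ramification divisors cannot simply be added up. Moreover, when the covers are not Galois, a large branch divisor may come from a contractible ramification divisor.

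\medskip

The passage to arithmetic uses the weak Bombieri--Lang statement:

\medskip\noindent
\textbf{(BL)} \emph{On a smooth projective geometrically integral variety of general type and of positive dimension, over a field finitely generated over $\Q$, the rational points are not Zariski-dense.}

\medskip\noindent
This was a conjecture until very recently. A proof over number fields was announced by Alp\"oge (see [T, \S1.4]), and a proof is given in the preprint [O]; see [RD, \S2] for the formulation over finitely generated fields. We have not checked that proof. Theorem 1.1 and Corollary 1.2 do not depend on it. The statements which do are marked (BL), and for them we need (BL) only over the finite extensions of $\kappa$.

A sequence of points of $X$ is \emph{generic} if each proper closed subset contains only finitely many of its terms.

\begin{theorem}[BL]
Let $X$ be a variety of positive dimension over $\kappa$ and let $\Omega\subset X(\kappa)$ be any Zariski-dense set. There exist a generic sequence $x_1,x_2,\dots$ in $\Omega$ and an algebraic extension $L$ of $\kappa(X)$ such that:
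\begin{itemize}
\item[(i)] $L/\kappa(X)$ has only finitely many subextensions of each degree;
\item[(ii)] if $\pi:Y\to X$ is a cover and $\kappa(Y)$ has no $\kappa(X)$-embedding in $L$, then $x_j\in\pi(Y(\kappa))$ for only finitely many $j$;
\item[(iii)] for each monic separable $P\in\kappa(X)[T]$ and all large $j$, the Galois group of $P(x_j,T)$ over $\kappa$ is isomorphic, as a permutation group, to the Galois group of $P$ over $L$.
\end{itemize}
\end{theorem}

In particular, let $F_d$ be the compositum of the subextensions of $L$ of degree at most $d!$. It is a finite extension of $\kappa(X)$, and every polynomial of degree at most $d$ over $\kappa(X)$ which is irreducible over $F_d$ stays irreducible at $x_j$ for all large $j$. Note that (BL), applied to one cover at a time, says nothing about covers which are, say, rational varieties or K3 surfaces.

\begin{corollary}[BL]
Let $X$ be a normal variety of positive dimension over $\kappa$, let $\Omega\subset X(\kappa)$ be Zariski-dense and let $d\ge1$. There is a proper closed subset $\Sigma\subset X$ with the following property. If $\pi_i:Y_i\to X$ are finitely many covers of degree at most $d$, each ramified over some prime divisor not contained in $\Sigma$, then $\Omega\setminus\bigcup_i\pi_i(Y_i(\kappa))$ is Zariski-dense.
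\end{corollary}

The question of Corvaja and Zannier is whether $\Sigma$ can be taken empty when $X$ is smooth and projective and $\Omega=X(\kappa)$. We make no claim about this. For general $\Omega$ the set $\Sigma$ is needed, and it must depend on $d$:

\begin{example}
Let $f(z)=z^2+1$ and let $\Omega\subset\A^1(\Q)$ be the orbit of $0$. For each $k$, all but finitely many points of $\Omega$ lift to the cover given by the iterate $f^k$, which is ramified over $f^k(0)$. So no $\Sigma$ serves for all degrees, and $L$ has infinite degree over $\Q(z)$.
\end{example}

A finite exceptional set can be avoided by moving the covers. This gives the first application.

\begin{theorem}[BL]
Let $X$ and $\Omega$ be as in Corollary 1.4. For $i=1,\dots,r$ let $\pi_i:Y_i\to X$ be a cover ramified over a prime divisor $D_i$. Suppose that either
\begin{itemize}
\item[(a)] $\Gamma$ is a group of $\kappa$-automorphisms of $X$ under which each $D_i$ has an infinite orbit; or
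\item[(b)] $X$ is a homogeneous space of a connected algebraic group $G$, and $\Gamma$ is any Zariski-dense subset of $G(\kappa)$.
\end{itemize}
Then $(\Gamma\cdot\Omega)\setminus\bigcup_i\pi_i(Y_i(\kappa))$ is Zariski-dense.
\end{theorem}

By (a), a smooth projective variety with dense rational points has the weak Hilbert property as soon as its group of $\kappa$-automorphisms has no finite orbit on prime divisors. Case (b), with $X=G$ and with $\Omega=\Gamma$ a semigroup, gives back the non-lifting statements of [C] and [C-D-J-L-Z], which were of course proved there without (BL). It also shows how little of the group structure is needed. Corvaja's theorem fails for a single dense set, but it holds for the product of any two.

The second application concerns one rational map, which need not be invertible. We call a subset of $\N$ \emph{negligible} if its upper Banach density is zero.

\begin{theorem}[BL]
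Let $f:X\dashrightarrow X$ be a rational map and $\pi:Y\to X$ a finite morphism, both defined over $\kappa$. Let $x\in X(\kappa)$ be a point whose forward orbit is well defined. Then
\[
\{n\in\N: f^n(x)\in\pi(Y(\kappa))\}
\]
is the union of finitely many arithmetic progressions and a negligible set.
\end{theorem}

The progressions come from covers to which an iterate of $f$ lifts (Proposition 5.1). The negligible set cannot be omitted, as one sees from $f(z)=z+1$ and $\pi(y)=y^2$. For $X=Y=\PP^1$ and $\deg f\ge2$, the statement without a negligible set was conjectured by Cahn, Jones and Spear [C-J-S] and proved by Pakovich [P].

Finally we return to the arithmetic source of [C]. Zannier [Z1] proved Pisot's conjecture that a linear recurrence sequence consisting of $d$-th powers is the $d$-th power of another one, and [F-Z] extends this to all monic equations. Recall that a sequence is \emph{holonomic} if it satisfies a non-trivial linear recurrence with polynomial coefficients; equivalently, its generating series is D-finite.

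\begin{theorem}[BL]
Let $a_1(n),\dots,a_d(n)$ be holonomic sequences with values in $\kappa$. The set of $n\in\N$ for which the equation
\begin{equation}\label{hol}
t^d+a_1(n)t^{d-1}+\dots+a_d(n)=0
\end{equation}
has a solution $t\in\kappa$ is the union of a negligible set and finitely many arithmetic progressions. On each of these progressions the equation has a holonomic solution with values in $\kappa$. If it is solvable in $\kappa$ for every $n$, it has such a solution on the whole of $\N$.
\end{theorem}

Thus a holonomic sequence of $d$-th powers is the $d$-th power of a holonomic sequence.

\medskip

The plan of the paper is as follows. In \S2 we treat Galois extensions. The main difficulty is to descend from the Galois closure to $L$. If Theorem 1.1 fails, there is a linear form $\alpha$ on divisor classes, which behaves like a height, such that $\alpha(K_Y)\le0$ at every finite level $Y$ of $L$. In \S3 we show that, along a sequence of linearly disjoint extensions, such a form becomes almost Galois-invariant on nef classes. In \S4 we use this to bound $\alpha$ on the pluricanonical systems of the Galois closures. In \S5 we contradict this bound by a theorem of Hacon, McKernan and Xu, and then deduce the remaining statements.

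\section{Galois extensions}

In \S\S2--4, $F$ is a finitely generated extension of $\C$ of transcendence degree $n\ge1$, and $\bar F$ is an algebraic closure of $F$. All subfields of $\bar F$ are understood to contain $\C$. A finitely generated field is called uniruled, or of general type, if its smooth projective models are. A finite extension of a field of general type is of general type. We use equivariant resolution of singularities freely.

\begin{lemma}
A finite group of birational automorphisms of a rationally connected variety of dimension at most $n$, over a field of characteristic zero, has order bounded in terms of $n$ and of its exponent.
\end{lemma}

\begin{proof}
We may suppose that the field is algebraically closed, the variety is smooth and projective, and the action is regular. By [P-S, Theorem 4.2], whose hypothesis was established by Birkar [B], a subgroup of index bounded in terms of $n$ has a fixed point. This subgroup acts faithfully on the tangent space there. By Jordan's theorem it has a diagonalizable subgroup of bounded index, and the latter has at most $n$ generators.
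\end{proof}

\begin{proposition}
Let $W/F$ be a compositum of Galois extensions of bounded degree, and put $G=\Gal(W/F)$. Suppose that no finite subextension of $W/F$ is of general type. Then there is a $G$-stable subfield $Z\subset W$, of transcendence degree less than $n$, with $[W:ZF]<\infty$.
\end{proposition}

\begin{proof}
\emph{First case: every finite Galois subextension $W'$ is uniruled.} Let $Z(W')\subset W'$ be the function field of the base of the maximal rationally connected fibration. Its transcendence degree is less than $n$. This fibration is functorial for dominant rational maps [K, IV.5.5], so the union $Z$ of the fields $Z(W')$ is a $G$-stable field of transcendence degree less than $n$. The image of $\Gal(W/ZF)$ in $\Gal(W'/F)$ acts faithfully and birationally on the generic fibre of the fibration. Since $G$ has finite exponent, Lemma 2.1 bounds the order of this image independently of $W'$. Hence $\Gal(W/ZF)$ is finite.

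\medskip

\emph{Second case: some finite Galois subextension $W_0$ is not uniruled.} Let $X_0$ be a smooth projective model of $W_0$ on which $\Gal(W_0/F)$ acts. By [B-D-P-P], $K_{X_0}$ is pseudo-effective. Let $\cB$ be the set of prime divisors of $X_0$ which ramify in $W$. It is $G$-stable.

We first note that $K_{X_0}+B$ is not big when $B$ is a finite sum of members of $\cB$. Indeed, take a finite Galois subextension of $W/W_0$ in which all components of $B$ ramify, and a smooth projective model $V$ of it with a morphism $g:V\to X_0$. Each component of $g^*B$ is either contracted by $g$, or dominates a component of $B$. In the latter case it is ramified, because the extension is Galois. So the ramification divisor of $g$ is at least $t\,g^*B$ for some $t\in(0,1]$, and
\[
K_V-g^*\bigl((1-t)K_{X_0}+t(K_{X_0}+B)\bigr)
\]
is effective. If $K_{X_0}+B$ were big, $V$ would be of general type.

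Next we construct a fibration from logarithmic forms, by a device going back to Jouanolou [J]. Let $\cL$ be the complex vector space of closed rational $1$-forms on $X_0$ whose poles are simple and belong to $\cB$. Choose $\omega_1,\dots,\omega_r\in\cL$ forming a basis of the $W_0$-span of $\cL$. Write each $\omega\in\cL$ as $\sum c_i\omega_i$, and let $Z_0\subset W_0$ be the field generated by all the coefficients $c_i$ which arise. It does not depend on the basis, so it is $G$-stable.

We claim that $Z_0$ has transcendence degree less than $n$. From $d\omega=0$ we get $\sum dc_i\wedge\omega_i=0$, hence $dc_i\wedge\omega_1\wedge\dots\wedge\omega_r=0$ for each $i$. So the transcendence degree is at most $r$. Suppose that it equals $n$; then $r=n$. By Cramer's rule, each coefficient is the quotient of a wedge product of $n$ members of $\cL$ by $\omega_1\wedge\dots\wedge\omega_n$. At the generic point of a divisor $u=0$, a closed form with a simple pole is a regular multiple of $du/u$ plus a regular form. These wedge products therefore have simple poles. Thus $n$ algebraically independent functions are ratios of sections of some $K_{X_0}+B$. Then $K_{X_0}+B$ is big, which we have excluded.

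Call a prime divisor of $X_0$ \emph{horizontal} if its valuation is trivial on $Z_0$. We claim that $\cB$ has only finitely many horizontal members. A horizontal divisor which is not a pole of any $\omega_i$ is not a pole of any $\omega\in\cL$. If $\cB$ contained infinitely many such divisors, a non-zero integral combination $D$ of them would have zero class in $H^2(X_0,\mathbb Z)$. The bundle $\mathcal O(D)$ would be flat, and the logarithmic derivative of its canonical rational section would be a member of $\cL$ with residue $D$. This is a contradiction.

Choose a variety with function field $Z_0$, and a dense open subset of $X_0$ which maps to it and meets no horizontal member of $\cB$. The generic fibre $U$ of this map is smooth over $Z_0$, and its prime divisors are horizontal. By purity of the branch locus, $W/W_0$ is unramified over $U$.

Let $\bar Z$ be the algebraic closure of $Z_0$ in $\bar F$, and put $Z=W\cap\bar Z$; this field is $G$-stable. The extension $W\bar Z/W_0\bar Z$ is generated by subextensions of bounded degree, and is unramified over a component of $U_{\bar Z}$. The \'etale fundamental group of this component is topologically finitely generated, so the extension is finite. Since $W$ and $\bar Z$ are linearly disjoint over $Z$, we obtain
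\[
[W:W_0Z]=[W\bar Z:W_0\bar Z]<\infty .\qedhere
\]
\end{proof}

\section{Conjugates of nef classes}

A \emph{model} is a normal projective variety $V$ of dimension $n$ whose function field is identified with a subfield of $\bar F$. Any two models are dominated by a third, through generically finite morphisms compatible with these identifications. Let
\[
\cN=\varinjlim N^1(V)_\R
\]
be the direct limit, under pull-back, of the spaces of real Cartier divisors modulo numerical equivalence. We omit pull-backs from the notation.

Whether a class is nef, big or pseudo-effective does not depend on the model on which it is read. We write $a\le b$ if $b-a$ is pseudo-effective. The intersection number of $n$ classes is computed on a model $V$ with $\C(V)\supset F$ and divided by $[\C(V):F]$. It is independent of $V$. Intersecting with $n-1$ nef classes preserves inequalities.

The group $\Gal(\bar F/F)$ acts on $\cN$ and preserves all of this structure. If $a$ is defined on a model of a field $E$, then $\sigma a$ depends only on the restriction of $\sigma$ to $E$.

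We need two inequalities for big and nef classes $a,b$. The first is Siu's [L, Theorem 2.2.15]:
\begin{equation}\label{siu}
b\le n\,\frac{a^{n-1}\cdot b}{a^n}\,a .
\end{equation}
The second is the Diskant inequality of Boucksom, Favre and Jonsson [B-F-J, Theorem F], in the following special case. Suppose $n\ge2$ and $a^n=b^n=1$, and put $u=a^{n-1}\cdot b$, so that $u\ge1$ by the Khovanskii--Teissier inequality. Then the largest real number $\tau$ with $\tau b\le a$ satisfies
\begin{equation}\label{diskant}
\tau\ge u^{1/(n-1)}-\bigl(u^{n/(n-1)}-1\bigr)^{1/n}.
\end{equation}

We call a linear form $\alpha:\cN\to\R$ \emph{positive} if it is positive on big classes. It is then non-negative on pseudo-effective classes.

\begin{proposition}
Let $\alpha$ be a positive linear form and let $\delta>0$. Let $E_1,E_2,\dots$ be a linearly disjoint sequence of finite extensions of $F$. For all but finitely many $i$ we have
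\[
\alpha(\sigma a)\le(1+\delta)\,\alpha(a)
\]
for every nef class $a$ on every model of $E_i$ and every $\sigma\in\Gal(\bar F/F)$.
\end{proposition}

\begin{proof}
If $n=1$, a class is determined by its degree and the Galois action is trivial. Let $n\ge2$, and suppose that the inequality fails for $k\ge2n$ indices, say $i=1,\dots,k$. We shall bound $k$.

We have nef classes $a_i$ on models of $E_i$, and conjugates $a_i'=\sigma_ia_i$, with
\begin{equation}\label{bad}
\alpha(a_i')>(1+\delta)\,\alpha(a_i).
\end{equation}
After adding small ample classes we may suppose the $a_i$ big. We may also multiply each $a_i$ by any positive number.

The function $(\sum t_ia_i)^n$ tends to infinity with $\max t_i$, so it has a minimum on the set where $t_i>0$ and $\prod t_i=1$. At this minimum the numbers $t_ia_i\cdot(\sum t_ja_j)^{n-1}$ are all equal. After rescaling we may therefore assume that $a=\sum a_i$ satisfies
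\[
a^n=1,\qquad a_i\cdot a^{n-1}=1/k\quad(i=1,\dots,k).
\]
By linear disjointness, a single automorphism agrees with $\sigma_i$ on $E_i$ for every $i$. So $a'=\sum a_i'$ is a conjugate of $a$, and $(a')^n=1$.

Put $c_i=a-a_i$, a big and nef class. We have
\[
1-c_i^n=a_i\cdot\sum_{j=0}^{n-1}a^jc_i^{n-1-j}\le\frac nk\le\frac12 .
\]
Again by linear disjointness, some automorphism sends $a_i$ to $a_i'$ and fixes $c_i$. Hence
\[
a_i'\cdot c_i^{n-1}=a_i\cdot c_i^{n-1}\le1/k ,
\]
and \eqref{siu} gives $a_i'\le(2n/k)\,c_i\le(2n/k)\,a$. It follows that
\[
a_i'\cdot a^{n-1}=a_i'\cdot c_i^{n-1}+a_i'\cdot a_i\cdot\sum_{j=0}^{n-2}a^jc_i^{n-2-j}
\le\frac1k+\frac{2n(n-1)}{k^2}.
\]
Summing over $i$, we find $1\le a^{n-1}\cdot a'\le1+2n^2/k$.

By \eqref{diskant}, $\tau_k\,a'\le a$ for a number $\tau_k$ which depends only on $n$ and $k$ and tends to $1$ as $k\to\infty$. On the other hand, \eqref{bad} gives $\alpha(a')>(1+\delta)\alpha(a)>0$. Thus $\tau_k<1/(1+\delta)$, and $k$ is bounded.
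\end{proof}

It will be important that the finite set of exceptional indices does not depend on the class $a$.

\section{An estimate for the ramification}

In this section $L\subset\bar F$ is an extension of $F$ such that no finite subextension of $L/F$ is of general type. Let $\mathcal K\subset\cN$ be the set of canonical classes of smooth models of the finite subextensions of $L/F$.

\begin{lemma}
There is a positive linear form $\alpha$ on $\cN$ which is non-positive on $\mathcal K$.
\end{lemma}

\begin{proof}
If a smooth model $Y'$ dominates a smooth model $Y$, then $K_Y\le K_{Y'}$. So each element of the convex hull of $\mathcal K$ is bounded above by an element of $\mathcal K$, and is therefore not big. The big classes form a convex cone which meets every line in an open set. By the Hahn--Banach theorem, a non-zero linear form $\alpha$ separates these two convex sets. Since one of them is a cone, we may take $\alpha\le0$ on $\mathcal K$ and $\alpha\ge0$ on big classes. By openness, $\alpha>0$ on big classes.
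\end{proof}

We fix such an $\alpha$ and put
\[
s=\sup\alpha(\mathcal K)\le0 .
\]

A non-zero space $\Lambda$ of sections of a line bundle on a model defines a rational map to a projective space, which becomes a morphism on a higher model. The pull-back $M_\Lambda\in\cN$ of the hyperplane class is the \emph{moving part} of $\Lambda$. It is nef. If $\Lambda$ can be identified with a space of sections of a Cartier divisor $D$ on some model, then $M_\Lambda\le D$.

For a finite extension $W$ of $F$ we define
\[
\lambda(W)=\sup\frac{\alpha(M_\Lambda)}{m},
\]
where $m\ge1$ and $\Lambda$ runs through the non-zero spaces of regular $m$-canonical forms on a smooth model of $W$. We put $\lambda(W)=0$ if there are no such forms. Clearly $\lambda(W)\le\lambda(W')$ if $W\subset W'$, and $\lambda(W)>0$ if $W$ is of general type.

\begin{proposition}
Let $F\subset F_1\subset E\subset L$, with $E$ finite over $F$ and generated over $F_1$ by extensions of degree at most $d$. Let $W$ be the Galois closure of $E/F_1$. Let $\delta>0$, and suppose that $\alpha(\sigma a)\le(1+\delta)\alpha(a)$ for all nef classes $a$ on models of $E$ and all $\sigma\in\Gal(\bar F/F_1)$. Then, for every smooth model $T$ with $\C(T)\subset F_1$ and every very ample divisor $H$ on $T$,
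\[
\lambda(W)\le d\,\Bigl(2\bigl(s-\alpha(K_T)\bigr)+(n+1)\,\delta\,\alpha(H)\Bigr).
\]
\end{proposition}

Neither $[E:F_1]$ nor $[F_1:\C(T)]$ appears in this bound.

\begin{proof}
Let $Y$ be a smooth model of $E$ with a morphism $g:Y\to T$. Put $\Lambda=H^0(Y,K_Y+(n+1)H)$.

By the vanishing theorems of Grauert--Riemenschneider and Kawamata--Viehweg, $H^i(T,g_*\omega_Y(jH))=0$ for $i,j>0$. So $g_*\omega_Y((n+1)H)$ is globally generated, by Castelnuovo--Mumford regularity [L, Theorem 1.8.5]. Hence $\Lambda$ has no base point above the open set over which $g$ is finite. The complement of this set has codimension at least two in $T$. The same argument for the identity map shows that $|K_T+(n+1)H|$ has no base points.

Let $M=M_\Lambda$. We have
\begin{equation}\label{M}
\alpha(M)\le s+(n+1)\alpha(H).
\end{equation}

We now choose a smooth model $X'$ of $F_1$ which dominates $T$ and has the following property. If $\pi:Y'\to X'$ is the normalization of $X'$ in $E$, then $Y'$ dominates $Y$, and the map defined by $\Lambda$ is a morphism on $Y'$. To obtain $X'$, take a model of $W$ on which $\Gal(W/F_1)$ acts and which dominates the graph of this map, and resolve the singularities of its quotient by the group.

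Let $Q$ and $R$ be the ramification divisors of $X'\to T$ and of $\pi$, so that $K_{X'}=K_T+Q$. On $Y'$ we have a linear equivalence of Weil divisors
\begin{equation}\label{fixed}
M\sim\pi^*K_{X'}+R+(n+1)H-\Phi ,
\end{equation}
where $\Phi$ is the fixed part of $\Lambda$, viewed as a space of twisted $n$-forms on $Y'$.

We claim that the divisor $2\pi^*Q-\Phi$ is effective. Let $w$ be a prime divisor of $Y'$, lying above a prime divisor $v$ of $X'$ with ramification index $e_w$. Suppose first that $v$ maps onto a divisor of $T$. Then $Y'\to Y$ is an isomorphism at the generic point of $w$, and this point is not a base point. So $w$ does not occur in $\Phi$. Suppose next that $v$ is contracted in $T$. Then its coefficient $q_v$ in $Q$ is at least $1$. Since $\Lambda$ contains the pull-back of the free system $|K_T+(n+1)H|$, the coefficient of $w$ in $\Phi$ is at most its coefficient in $\pi^*Q+R$. The latter is
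\[
e_wq_v+e_w-1\le2e_wq_v .
\]
The claim follows.

Put $e=[E:F_1]$ and $\Delta=\frac1e\pi_*R$. The class $\overline M=\frac1e\pi_*M$ is the average of the conjugates of $M$ over $F_1$. By the hypothesis, by \eqref{M}, and because $s\le0$,
\[
\alpha(\overline M)\le s+(n+1)(1+\delta)\,\alpha(H).
\]
Pushing \eqref{fixed} forward and using the claim, we get
\[
\Delta\le\overline M-(n+1)H-K_{X'}+2Q=\overline M-(n+1)H+K_{X'}-2K_T .
\]
As $\alpha(K_{X'})\le s$, this yields
\begin{equation}\label{Delta}
\alpha(\Delta)\le2\bigl(s-\alpha(K_T)\bigr)+(n+1)\,\delta\,\alpha(H).
\end{equation}

Let $B$ be the reduced branch divisor of $\pi$, and let $v$ be a component of $B$. The coefficient of $v$ in $\Delta$ is $1-c/e$, where $c$ is the number of cycles of a generator of inertia at $v$ acting on the $F_1$-embeddings of $E$. Now $v$ ramifies in one of the extensions of degree at most $d$ which generate $E$. The generator moves at least two embeddings of that extension, hence at least $2e/d$ embeddings of $E$. So $c\le e-e/d$, and therefore $B\le d\Delta$.

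Finally, the normalization of $X'$ in $W$ is branched only along $B$. On this model, every regular $m$-canonical form of $W$ is a section of the pull-back of $m(K_{X'}+B)$. If there are such forms, we conclude that
\[
\lambda(W)\le\alpha(K_{X'}+B)\le d\,\alpha(\Delta).
\]
If there are none, the inequality $\lambda(W)\le d\,\alpha(\Delta)$ is trivial. Now apply \eqref{Delta}.
\end{proof}

\section{Proof of the main theorems}

We shall use the following theorem of Hacon, McKernan and Xu [H-M-X, Theorem 1.4(3)].

\medskip\noindent
\emph{There is an integer $m_0=m_0(n)$ such that, if a finite group $G$ acts faithfully on a smooth projective $n$-dimensional variety $V$ of general type, then the ratios of the $G$-invariant regular $m_0$-canonical forms generate $\C(V)^G$.}

\begin{proof}[Proof of Theorem 1.1]
We argue by induction on the transcendence degree $n$ of $F$. For $n=0$ the hypothesis cannot hold. Let $n\ge1$, and suppose that $L$ contains no field of general type of positive transcendence degree.

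\medskip

\emph{Step 1: reduction to a linearly disjoint sequence.} Among all pairs $(F',d)$ such that $F'$ is a finite subextension of $L/F$ and $L/F'$ has infinitely many subextensions of degree $d$, choose one with $d$ minimal. Then $d\ge2$. Replace $F$ by $F'$.

Let $F''$ be any finite subextension of $L/F$. The map $E\mapsto EF''$, on subextensions of degree $d$, has finite fibres. By the minimality of $d$, we have $[EF'':F'']=d$ for all but finitely many $E$. We can therefore choose inductively a linearly disjoint sequence $L_1,L_2,\dots$ of subextensions of degree $d$. We replace $L$ by their compositum.

\medskip

\emph{Step 2: Galois closures of general type.} Fix $i_0$, and let $W$ be the Galois closure over $F$ of the compositum of the $L_i$ with $i>i_0$. We claim that $W/F$ has a finite subextension of general type.

If not, Proposition 2.2 provides a field $Z$. Put $G=\Gal(W/F)$, $G_0=\Gal(W/ZF)$ and $F_0=Z\cap F$. The group $G_0$ is finite, and $Z/F_0$ is Galois with group $G/G_0$. The field $F_0$ is finitely generated and has transcendence degree less than $n$.

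Choose $m$ with $d^m>|G_0|$. Divide the $L_i$ with $i>i_0$ into groups of $m$, and let $L_1',L_2',\dots$ be the composita of the groups. The degree of $Z\cap L_j'$ over $F_0$ is the index of $G_0\Gal(W/L_j')$ in $G$. It is greater than $1$ and at most $d^m$. Two of the fields $Z\cap L_j'$ intersect in $F_0$, so they are all distinct. By induction, $Z\cap L$ contains a field of general type of positive transcendence degree. This contradiction proves the claim.

Consequently we can cut the sequence $L_1,L_2,\dots$ into consecutive finite blocks, with composita $E_1,E_2,\dots$, so that the Galois closure $W_i$ of $E_i/F$ is of general type for every $i$. The sequence $(E_i)$ is linearly disjoint. Let $\alpha$, $s$ and $\lambda$ be as in \S4.

\medskip

\emph{Step 3: $\inf_i\lambda(W_i)>0$.} Fix an index $j$ for which the conclusion of Proposition 3.1 holds with $\delta=1$. Let $i$ be arbitrary. By the theorem quoted above, there are invariant regular $m_0$-canonical forms $\eta_0,\dots,\eta_n$ of $W_i$ such that the ratios $\eta_1/\eta_0,\dots,\eta_n/\eta_0$ form a transcendence basis of $F$.

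These ratios define a model $T=\PP^n$ with $\C(T)\subset F$. Its hyperplane class $H$ is the moving part of the span of the forms, so $\alpha(H)\le m_0\lambda(W_i)$. Moreover $s-\alpha(K_T)\le(n+1)\alpha(H)$. Proposition 4.2, with $F_1=F$ and $E=E_j$, gives
\[
0<\lambda(W_j)\le3d(n+1)\,\alpha(H)\le3d(n+1)\,m_0\,\lambda(W_i).
\]

\emph{Step 4: $\inf_i\lambda(W_i)=0$.} Let $\varepsilon>0$. By the definition of $s$, there are an integer $k$ and a smooth model $T$ of $F_1=E_1\cdots E_k$ with $s-\alpha(K_T)<\varepsilon$. Let $H$ be very ample on $T$, and define $\delta$ by $(n+1)\delta\alpha(H)=\varepsilon$.

The fields $F_1E_i$, for $i>k$, form a linearly disjoint sequence over $F_1$. By Proposition 3.1, applied over $F_1$, one of them satisfies the hypotheses of Proposition 4.2 with this $\delta$. Its Galois closure over $F_1$ contains $W_i$, since every $F$-embedding of $E_i$ extends to an $F_1$-embedding of $F_1E_i$. Hence $\lambda(W_i)\le3d\varepsilon$.

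\medskip

Steps 3 and 4 contradict each other, and the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary 1.2]
Call a dominant component of $Y_1\times_X\cdots\times_XY_k$ bad if it dominates no positive-dimensional variety of general type. There are finitely many components for each $k$, and a bad one lies above a bad component for $k-1$. If bad components existed for all $k$, K\"onig's lemma would give an infinite tower of them. The union of their function fields would contradict Theorem 1.1.
\end{proof}

\begin{proof}[Proof of Theorem 1.3]
We use the non-standard point of view of Gilmore and Robinson [G-R]. The field $F=\kappa(X)$ is countable, and $X$ has countably many closed subsets. So $\Omega$ contains a generic sequence $(x_j)$. Passing to a diagonal subsequence, we may assume that, for each monic $P\in F[T]$, the polynomial $P(x_j,T)$ has a root in $\kappa$ either for all large $j$ or for only finitely many $j$.

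Let ${}^*\kappa$ be the ultrapower of $\kappa$ along a non-principal ultrafilter on the indices. The map $\varphi\mapsto(\varphi(x_j))_j$ embeds $F$ in ${}^*\kappa$. Let $L$ be the algebraic closure of $F$ in ${}^*\kappa$. The first of the two alternatives holds exactly when $P$ has a root in $L$.

Over a dense open subset of $X$, any cover $\pi:Y\to X$ is given by a monic equation. Hence $x_j\in\pi(Y(\kappa))$ for all large $j$ if $\kappa(Y)$ has an $F$-embedding in $L$, and for only finitely many $j$ otherwise. This proves (ii).

Let $P$ be as in (iii), with splitting field $W$ over $F$ and Galois group $G$. For large $j$, the Galois group of $P(x_j,T)$ is a decomposition group at $x_j$. It is conjugate into a given subgroup $G'\subset G$ exactly when $x_j$ lifts to a rational point of the cover with function field $W^{G'}$. For large $j$ this happens exactly when $W^{G'}$ embeds in $L$, that is, when the Galois group of $P$ over $L$ is conjugate into $G'$. Since $G'$ is arbitrary, the two groups are conjugate. This proves (iii).

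It remains to prove (i). Every finite subextension of $L/F$ is the function field of a cover $Y$ to which almost all the $x_j$ lift. So $Y(\kappa)$ is Zariski-dense, and $Y$ is geometrically integral. Embed $\kappa$ in $\C$. It follows that $L\otimes_F\C(X)$ is a field.

If (i) fails, this field has infinitely many subextensions of one degree over $\C(X)$. By Theorem 1.1, there are a cover $Y$ as above and a dominant rational map from $Y_\C$ to a smooth projective variety $V$ of general type and of positive dimension. Spread these data out over a finitely generated $\kappa$-algebra and specialize at a general closed point. Plurigenera do not decrease under specialization, so we may assume that $V$ and the map are defined over a finite extension $\kappa'$ of $\kappa$. Then $V(\kappa')$ is Zariski-dense, which contradicts (BL).
\end{proof}

\begin{proof}[Proof of Corollary 1.4]
Let $\Sigma$ be the union of the prime divisors of $X$ which ramify in one of the finitely many subextensions of $L$ of degree at most $d$. No $\kappa(Y_i)$ embeds in $L$ over $\kappa(X)$. Hence all but finitely many terms of the generic sequence lie outside $\bigcup_i\pi_i(Y_i(\kappa))$.
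\end{proof}

\begin{proof}[Proof of Theorem 1.6]
Let $\Sigma$ be given by Corollary 1.4 with $d=\max_i\deg\pi_i$. It suffices to find $\gamma\in\Gamma$ with $\gamma^{-1}(D_i)\not\subset\Sigma$ for all $i$. Indeed, the corollary then applies to the covers $\gamma^{-1}\circ\pi_i$, and shows that $\gamma\Omega\setminus\bigcup_i\pi_i(Y_i(\kappa))$ is dense.

In case (a), the unsuitable elements form finitely many cosets of the stabilizers of the $D_i$. These stabilizers have infinite index, so the cosets do not cover $\Gamma$, by Neumann's lemma [N]. In case (b), the unsuitable elements lie in a proper closed subset of $G$.
\end{proof}

We turn to orbits; from now on $n$ denotes an index. Let $f$ be a rational self-map of a positive-dimensional variety $X$ over $\kappa$, and suppose that the orbit $x_n=f^n(x)$ of $x\in X(\kappa)$ is well defined and Zariski-dense.

The subsequence along any infinite arithmetic progression is again dense, since finitely many of its images cover a tail of the orbit. By [B-G-T, Corollary 1.5], the set of $n$ for which $x_n$ lies in a given closed subset is a finite union of arithmetic progressions and a negligible set. Hence it is negligible if the closed subset is proper.

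\begin{proposition}[BL]
In this situation let $\pi:Y\to X$ be a finite morphism, with $Y$ possibly reducible, and put $S=\{n:x_n\in\pi(Y(\kappa))\}$. Then $S$ is the union of a negligible set and finitely many progressions $\{a+pm:m\in\N\}$. For each progression there are a normal variety $X'$, a finite surjective morphism $q:X'\to X$, an integer $0\le i\le a$, a point $x'\in X'(\kappa)$ above $x_{a-i}$, and rational maps $g:X'\dashrightarrow X'$ and $\theta:X'\dashrightarrow Y$, regular at all points above the orbit, such that
\[
q\circ g=f^p\circ q,\qquad\pi\circ\theta=f^i\circ q .
\]
In particular $\theta(g^m(x'))$ is a rational point above $x_{a+pm}$.
\end{proposition}

\begin{proof}
Put $F=\kappa(X)$. For a finite product $E$ of finite extensions of $F$, let $X_E$ be the normalization of $X$ in $E$. Let $S(E)$ be the set of $n$ such that $x_n$ lifts to $X_E(\kappa)$. The set $S$ is the union of a negligible set and the sets $S(E)$, where $E$ runs through the function fields of the dominant components of $Y$. So we may consider one such field $E$.

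Let $E^{(i)}$ be the base change of $E$ by $(f^i)^*:F\to F$. There is a natural rational map $X_{E^{(i)}}\dashrightarrow X_E$ above $f^i$. It is regular above the domain of $f^i$, because its source is normal and $X_E\to X$ is finite. Over a dense open set it identifies $X_{E^{(i)}}$ with the fibre product. Thus $i+S(E^{(i)})$ is contained in $S(E)$, and the difference is negligible.

The number of factors of $E^{(i)}$ is non-decreasing in $i$ and bounded. Replacing $E$ by the factors of a suitable $E^{(i)}$, we may assume that every $E^{(i)}$ is a field. We may also assume that $S(E)$ is not negligible.

If a set $A\subset\N$ is not negligible, the pigeonhole principle gives arbitrarily large $i$ such that $A\cap(A-i)$ is not negligible. So we can choose inductively $0=i_1<i_2<\cdots$ such that none of the sets
\[
S_k=\bigcap_{j\le k}\bigl(S(E)-i_j\bigr)
\]
is negligible. The points $x_n$ with $n\in S_k$ are then dense. Hence there is a generic sequence $(x_{n_k})$ with $n_k\in S_k$. Let $\Omega$ be the set of its terms.

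For each $j$, all but finitely many points of $\Omega$ lift to the cover with function field $E^{(i_j)}$. These covers have the same degree. By Theorem 1.3 they fall into finitely many equivalence classes. Thus $E^{(i)}\simeq E^{(i+p)}$ over $F$, for some $i\ge0$ and $p\ge1$.

Put $X'=X_{E^{(i)}}$. The natural map $X_{E^{(i+p)}}\dashrightarrow X'$ becomes a self-map $g$ of $X'$ above $f^p$, and the natural map $X'\dashrightarrow X_E$ gives $\theta$. The map $g$ shows that $S(E^{(i)})$ is stable under adding $p$. So this set is a finite union of progressions of difference $p$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem 1.7]
The closures of the tails of the orbit form a decreasing sequence. After discarding finitely many terms, they are all equal. The map $f$ permutes the irreducible components of this closure, so some iterate $f^p$ preserves each of them.

The closures of the $p$ subsequences $(f^{r+pm}(x))_m$ cover the closure of the orbit. They have the same dimension, because $f$ maps a dense subset of each onto a tail of the next. Each lies in a component, so each is a component. If the components are points, there is nothing to prove. Otherwise we restrict $\pi$ to each component and apply Proposition 5.1 to $f^p$.
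\end{proof}

\begin{proof}[Proof of Theorem 1.8]
We may discard finitely many indices and treat residue classes separately. So we may assume that the $a_j(n)$ are fixed linear forms in the entries of matrices $U(n)\in\GL_N(\kappa)$ satisfying $U(n+1)=A(n)U(n)$. Here $A\in\GL_N(\kappa(z))$ is defined and invertible at each $n\in\N$. The points $x_n=(n,U(n))$ form an orbit of the map
\[
f(z,U)=(z+1,A(z)U)
\]
on $\A^1\times\GL_N$. As in the previous proof, we may assume that the closure $X$ of this orbit is irreducible.

Equation \eqref{hol} defines a closed subset $Y\subset X\times\A^1$, finite over $X$. Apply Proposition 5.1 and fix one of its progressions. Let $t\in\kappa(X')$ be the last coordinate of $\theta$. The sequence $t(g^m(x'))$ solves \eqref{hol} at $n=a+pm$, and we must show that it is holonomic. The varieties $X$ and $X'$ have dense rational points, so they are geometrically integral. A sequence in $\kappa$ which is holonomic over $\bar\kappa$ is holonomic over $\kappa$. We therefore extend scalars to $\bar\kappa$.

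We first recall why $X$ is generically a torsor, as in the Picard--Vessiot theory of [vdP-S]. Right multiplication by $\GL_N$ commutes with $f$. Suppose that a closed set $Z\subset X$ is mapped into itself by $f^p$, where defined, and contains a point $x_nh$ with $n\in\N$ and $h\in\GL_N(\bar\kappa)$. Then it contains all the points $x_{n+pm}h$, hence it contains $Xh$. Comparing dimensions, we get
\begin{equation}\label{minimal}
Z=X=Xh .
\end{equation}
Let $G\subset\GL_N$ be the stabilizer of $X$. Taking $Z=X$, we see that the fibre of $X$ above each $n\in\N$ is a single $G$-orbit. So the generic fibre $X_\eta$ of $X\to\A^1$ is a $G$-torsor over $\bar\kappa(z)$.

The map $f^p$ induces an automorphism of the scheme $X_\eta$, and $g$ is an automorphism of $X'_\eta$ above it. The branch divisor of $X'_\eta\to X_\eta$ is therefore invariant. If it were not empty, its closure in $X$ would meet the fibre above some $n\in\N$, contradicting \eqref{minimal}. By purity, $X'_\eta\to X_\eta$ is \'etale.

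The Lie algebra $\mathfrak g$ of $G$ acts on $X_\eta$ by vector fields which commute with $f^*$ and span the tangent bundle. They lift uniquely to $X'_\eta$, and by uniqueness the lifts commute with $g^*$.

Over an algebraic closure of $\bar\kappa(z)$, each component of $X'_\eta$ is a connected finite \'etale cover of the identity component of $G$. It is therefore a linear algebraic group, defined over $\bar\kappa$, on which $\mathfrak g$ acts by the left-invariant vector fields. Regular functions on such a group lie in finite-dimensional representations. The function $t$ is regular on $X'_\eta$, since it is integral over $\mathcal O(X_\eta)$. Hence $t$ is annihilated by a left ideal $I$ of finite codimension in the enveloping algebra $\mathcal U$ of $\mathfrak g$ over $\bar\kappa$.

Consider the $\bar\kappa(z)$-vector space
\[
\mathcal V=\{u\in\mathcal O(X'_\eta):Iu=0\}.
\]
It contains $t$ and is stable under $g^*$. It is also finite-dimensional. Indeed, a function $u$ is determined by the values of all the $Du$, for $D\in\mathcal U$, at one closed point of $X'_\eta$; and for $u\in\mathcal V$ these values depend only on $D$ modulo $I$.

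So there is a non-trivial relation $\sum_jc_j(z)\,t\circ g^j=0$ with polynomial coefficients $c_j$. Evaluating it at $g^m(x')$, where $z=a-i+pm$, gives the required recurrence.

If \eqref{hol} is solvable for every $n$, the finitely many progressions have negligible complement, so they contain all large integers. Holonomic sequences are stable under restriction to progressions, under interlacing, and under changing finitely many terms. This proves the last assertion.
\end{proof}

\end{document}
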